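\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}_d}
\newcommand{\HH}{\mathbb{H}_d}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\mf}{\mathfrak}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Nm}{Nm}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1.}}
\newcommand{\fin}{\begin{flushright}$\blacksquare$\end{flushright}}

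\title{Asymptotic rank of Heegner points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{\textit{Mathematics Subject Classification:} 11G05, 11G40, 11G50.}

\begin{document}

\begin{abstract}
Let $E$ be an elliptic curve over $\Q$. For every large odd fundamental discriminant $d<0$ satisfying the Heegner hypothesis, the Heegner points of discriminant $d$ on $E$ are shown to generate a group of rank at least $|d|^{1/4-\eps}$. Equivalently, $L'(E,\chi,1)\neq0$ for that many class group characters $\chi$. The known method, by subconvexity, would give only the exponent $1/6$ even with a Weyl bound. Using the recent zero-free half-plane for Hecke $L$-functions, we also determine asymptotically all the angles between conjugate Heegner points, and we prove a polynomial form of the finiteness theorem of Buium and Poonen: a subgroup of $E(\overline{\Q})$ of rank $r$ contains $O_E(1+r^{46})$ Heegner points, all these discriminants taken together.
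\end{abstract}

\maketitle
\tableofcontents

\section{Description of the problem}

A Heegner point of discriminant $d$ on an elliptic curve $E$ is defined over the Hilbert class field $\HH$ of $\Q(\sqrt d)$. It comes with $h_d=|d|^{1/2+o(1)}$ conjugates of the same height. G.~Ricotta and T.~Vidick (\cite{RV}) estimated this height on average over $d$ and drew attention to the angles between the conjugates. The height is now well understood (\cite{RT,Te2}). The dimension $r_d$ of the lattice spanned by the conjugates is not. The conjecture of Birch and Swinnerton-Dyer implies that $E(\HH)$ has rank at least $h_d$, and one expects Heegner points to account for nearly all of it.

N.~Templier (\cite{Te1}) proved that $r_d>|d|^\delta$ for large $|d|$, where $\delta$ is essentially the saving in a subconvex bound for Rankin--Selberg $L$-functions. He records the value $1/1057$. Subconvex bounds have since improved (see \cite{HY}), but even the Weyl bound would only give $\delta=1/6$. We shall show that
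\[
r_d\ge |d|^{1/4-\eps}
\]
for \emph{every} large $d$ in the family of \cite{RV} (Theorem \ref{rank}). We shall then pass from a full Galois orbit to an arbitrary collection of Heegner points, and show that \emph{any $n$ of them, with $n$ large, span a group of rank $\gg n^{1/46}$} (Theorem \ref{count}). The earlier results in this direction (\cite{BP,PT}) say that this rank tends to infinity with $n$, without a rate. On the way we obtain an asymptotic formula for all the angles (Theorem \ref{angles}).

Like Ph.~Michel and A.~Venkatesh (\cite{MV}), we start from the Heegner points near the cusp, whose elliptic logarithms are exponentially small and of very different sizes. These authors obtained in this way the exponent $1/10$ under the Lindel\"of hypothesis. The new observation is that the Galois action turns any substantial loss of rank into a relation with coefficients of \emph{polynomial} size, and such logarithms satisfy no relation of that kind.

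Theorem \ref{rank} uses only classical results. Theorems \ref{angles} and \ref{count} also use the zero-free half-plane obtained in the 2026 preprints \cite{OA,CT,Liu}, which is stated as Theorem \ref{qrh}.

\section{Preliminaries}

Fix an elliptic curve $E/\Q$ of arbitrary conductor $N$, and a modular parametrization $\Phi:X_0(N)\to E$ over $\Q$ with $\Phi(\infty)=0$. Let $f=\sum a_ne^{2i\pi n\xi}$ be the newform of $E$ and put $\lambda(n):=a_n/\sqrt n$. Then $|\lambda(n)|\le\tau(n)$, where $\tau$ is the divisor function. We identify $E(\C)$ with $\C/\Lambda$, the lattice being scaled so that
\begin{equation}\label{phi}
\Phi(\xi)=\sum_{n\ge1}\frac{a_n}{n}e^{2i\pi n\xi}\bmod\Lambda .
\end{equation}
As in \cite{RV}, the discriminant $d$ runs over
\[
\mathcal D:=\{d<0\text{ squarefree}:\ d\equiv\nu^2\bmod 4N\text{ for some $\nu$ prime to }4N\}.
\]
These are the odd negative fundamental discriminants for which every prime factor of $N$ splits in $\K:=\Q(\sqrt d)$. We write $\mathcal O_d$, $\chi_d$, $G_d$ and $h_d$ for the ring of integers, the quadratic character, the class group and the class number of $\K$, and
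\[
D:=|d|,\qquad \LL:=\log D .
\]
Recall that $h_d\le D$ and $h_d\ll\sqrt D\LL$. An integral ideal is \emph{primitive} if no rational integer $k>1$ divides it. Implied constants, and the meaning of ``$D$ is large'', may depend on $E$, $\Phi$ and $\eps$.

\begin{definition}
Let $\mf n$ be one of the $2^{\omega(N)}$ ideals with $\mathcal O_d/\mf n\simeq\Z/N\Z$, and let $t=[\mf a]\in G_d$. The \emph{Heegner point} $P_t=P_{\mf a}$ attached to $(d,\mf n,t)$ is the image under $\Phi$ of the point $(\C/\mf a\mf n\to\C/\mf a)$ of $X_0(N)$. For fixed $\mf n$, we denote by $r_d$ the rank of the group generated by the $P_t$, $t\in G_d$.
\end{definition}

These points lie in $E(\HH)$. The inverse of the Artin symbol identifies $G_d$ with $\mathrm{Gal}(\HH/\K)$ in such a way that $\sigma P_t=P_{\sigma t}$ (\cite[Chapter II]{GZ}). Let $\langle\cdot,\cdot\rangle$ be the N\'eron--Tate pairing over $\HH$. Put
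\[
L_t(s):=L^{(N)}(2s-1,\chi_d)\sum_{\mf b\in t}\frac{a_{\Nm\mf b}}{(\Nm\mf b)^{s}},\qquad
L(E,\chi,s):=\sum_{t\in G_d}\chi(t)L_t(s),\qquad X:=\frac{ND}{4\pi^2}.
\]
Here $\mf b$ runs over integral ideals, $\chi$ is a character of $G_d$, and the superscript $(N)$ removes the Euler factors at the primes dividing $N$.

\begin{theorem}[B.H.~Gross--D.~Zagier \cite{GZ}]\label{gz}
The function $X^s\Gamma(s)^2L_t(s)$ is entire, bounded in vertical strips, and odd under $s\mapsto2-s$. There is $\kappa>0$, depending only on $E$ and $\Phi$, such that for $d\in\mathcal D$ with $D>4$ and for all $t\in G_d$,
\[
L_t'(1)=\kappa D^{-1/2}\langle P_1,P_t\rangle .
\]
\end{theorem}

Up to the factor $\kappa D^{-1/2}$, the numbers $L'(E,\chi,1)$ are therefore the eigenvalues of the Gram matrix of the $P_t$. Hence
\begin{equation}\label{eigen}
r_d=\#\{\chi\in\widehat{G}_d:\ L'(E,\chi,1)\ne0\}.
\end{equation}

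The next result is not used in Section \ref{sranks}. It is due to OpenAI (\cite{OA}) for Dirichlet $L$-functions. Over arbitrary number fields it is due to D.~Cureton and J.~Thorner (\cite{CT}) with $31/32$ in place of $7/8$, and to B.~Liu in the form below.

\begin{theorem}[{\cite[Main theorem]{Liu}}]\label{qrh}
The $L$-function of a Hecke character of finite order of a number field has no zero in the half-plane $\Re s>7/8$.
\end{theorem}

We need only its standard consequences. They are proved as under the Riemann hypothesis (\cite[\S5.7]{IK}), with $7/8$ in place of $1/2$. For $\chi\in\widehat G_d$, $2\le x\le D$ and real $u$ with $|u|\le D$, the explicit formula gives
\begin{equation}\label{pnt}
\sum_{\substack{\mf p\text{ split}\\ x<\Nm\mf p\le2x}}\chi(\mf p)(\Nm\mf p)^{iu}\log\Nm\mf p=\mathbf 1_{\chi=1}\int_x^{2x}v^{iu}\,\mathrm dv+O(x^{7/8}\LL^2).
\end{equation}
Moreover,
\begin{equation}\label{little}
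L(1,\chi_d)\gg\frac1{\log\LL},\qquad \frac{L'}{L}(1,\chi_d)\ll\log\LL,\qquad L(s,\chi_d)\ll(D|s|)^{\eps}\quad\Bigl(\Re s\ge\frac{15}{16}\Bigr).
\end{equation}

\section{The ranks}\label{sranks}

\subsection{Setting up}

For an integer $a\ge1$, put
\[
y(a):=\frac{\pi\sqrt D}{Na}.
\]

\begin{lemma}\label{log}
Let $\mf a$ be an integral ideal of norm $a$. If $\mf a\mf n$ is primitive and $y(a)\ge2$, then $P_{\mf a}=z\bmod\Lambda$ for some $z\in\C$ with $\frac12e^{-y(a)}\le|z|\le\frac32e^{-y(a)}$.
\end{lemma}

\step{Proof of Lemma \ref{log}} Write $\mf a\mf n=\Z Na+\Z\frac{b+\sqrt d}2$. The group $\mathcal O_d/\mf a\mf n$ is cyclic, so it has only one subgroup of index $a$, and thus $\mf a=\Z a+\Z\frac{b+\sqrt d}2$. Hence $P_{\mf a}=\Phi(\xi)$ with $\xi=(b+\sqrt d)/(2Na)$, and $|e^{2i\pi\xi}|=e^{-y(a)}$. Since $|a_n|\le2n$, the terms $n\ge2$ of \eqref{phi} contribute at most $2e^{-2y(a)}/(1-e^{-y(a)})\le\frac12e^{-y(a)}$.
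\fin

\begin{lemma}\label{tors}
The torsion subgroup of $E(\HH)$ has order at most $4D^2$.
\end{lemma}

\step{Proof of Lemma \ref{tors}} Since $\chi_d(2D-1)=-1$, some odd prime $p\le2D-1$ is inert in $\K$. It does not divide $N$. The principal ideal $p\mathcal O_d$ splits completely in $\HH$, so $\HH$ embeds in the unramified quadratic extension of $\Q_p$. As $p$ is odd, reduction is injective on the torsion of $E$ over that field. Finally $\#E(\mathbb F_{p^2})\le(p+1)^2\le 4D^2$.
\fin

\begin{lemma}\label{short}
Let $G$ be an abelian group of order $h$, let $v$ be an element of a $\Q[G]$-module, and let $t_1,\dots,t_m\in G$. If the $t_iv$ span a space of dimension $r<m$, then there are integers $n_i$, not all zero, such that
\[
\sum_{i=1}^m n_it_iv=0\qquad\text{and}\qquad |n_i|\le(mh)^{r/(m-r)}.
\]
\end{lemma}

\step{Proof of Lemma \ref{short}} We may assume $r\ge1$. Extend scalars to $\C$ and let $R$ be the set of characters $\chi$ such that the $\chi$-component of $v$ is non-zero. Since $v$ is rational, $R$ is stable under $\mathrm{Gal}(\overline\Q/\Q)$. The numbers
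\[
B_{ij}:=\sum_{\chi\in R}\overline{\chi(t_i)}\chi(t_j)
\]
are therefore rational integers, and $|B_{ij}|\le h$. A vector $(n_i)$ satisfies $\sum n_it_iv=0$ if and only if $\sum n_i\chi(t_i)=0$ for every $\chi\in R$. This holds if and only if it lies in the kernel of the Gram matrix $(B_{ij})$. So this matrix has rank $r$, and the relations are the solutions of $r$ linear equations in $m$ unknowns with integer coefficients bounded by $h$. Siegel's lemma (\cite[Lemma 2.9.1]{BG}) states that such a system has a non-zero integer solution bounded by $(mh)^{r/(m-r)}$.
\fin

\begin{remark}
The general bounds for relations in a Mordell--Weil group, such as that of Masser used in \cite[\S4]{PT}, involve heights and grow at least exponentially with the number of points. Lemma \ref{short} involves no height, and its bound is at most $mh$ as soon as $r\le m/2$.
\end{remark}

\begin{proposition}\label{sep}
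Let $D$ be large, $\Delta\ge3\LL$, $m\le D$, $Q\in E(\HH)$ and $t_1,\dots,t_m\in G_d$. Suppose that $t_iQ=z_i\bmod\Lambda$, where
\[
\tfrac14e^{-y_i}\le|z_i|\le2e^{-y_i},\qquad y_1\ge2\Delta,\qquad y_{i+1}\ge y_i+\Delta .
\]
Then the rank $r$ of the group generated by the $t_iQ$ satisfies $m-r\le3r\LL/\Delta$. In particular $r\ge m/2$.
\end{proposition}

\step{Proof of Proposition \ref{sep}} Suppose not, so that $r<m$ and $r/(m-r)<\Delta/(3\LL)$. Apply Lemma \ref{short} in $E(\HH)\otimes\Q$. Since $mh_d\le D^2$, there are integers $n_i$, not all zero, with $|n_i|\le e^{2\Delta/3}$, such that $\sum n_it_iQ$ is a torsion point. Put $z:=\sum n_iz_i$. By Lemma \ref{tors}, $kz\in\Lambda$ for some integer $1\le k\le4D^2$.

Let $j$ be the first index with $n_j\ne0$. As $e^{-\Delta/3}\le1/D$, we have
\[
|z|\ge e^{-y_j}\Bigl(\frac14-2e^{2\Delta/3}\sum_{l\ge1}e^{-l\Delta}\Bigr)\ge e^{-y_j}\Bigl(\frac14-\frac4D\Bigr)>0 .
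\]
On the other hand $|z|\le4e^{2\Delta/3-y_1}\le4D^{-4}$. Thus $kz$ is a non-zero element of the fixed lattice $\Lambda$ with $|kz|\le16D^{-2}$. This is impossible for large $D$.
\fin

\subsection{Rank of a Galois orbit}

\begin{theorem}\label{rank}
If $E$ is an elliptic curve over $\Q$ and $\eps>0$, then
\[
\operatorname{rank}E(\HH)\ \ge\ r_d\ \ge\ |d|^{1/4-\eps}
\]
for all but finitely many $d\in\mathcal D$.
\end{theorem}

\begin{remark}
The argument of \cite[Theorem 3]{MV} needs a hypothesis on small split primes. No such hypothesis is needed here, because Proposition \ref{sep} is most efficient for ideals of norm about $D^{1/4}$, which is exactly where the bound of Burgess begins to supply ideals.
\end{remark}

\step{Proof of Theorem \ref{rank}} Let $0<\eps<1/100$ and $A:=D^{1/4+\eps}$. Let $\mathcal N$ be the set of integers $a\le A$ which are prime to $N$ and are norms of primitive ideals.

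\step{Counting the norms} Put $U:=D^{1/4+\eps/2}$. Since $D$ is squarefree, the theorem of Burgess (\cite{Bu}) gives $\eta=\eta(\eps)\in(0,\eps/2]$ such that $\sum_{u\le x}\chi_d(u)\ll xD^{-\eta}$ for $x\ge U$. These sums are also bounded by $D$, so partial summation gives $\sum_{u>U}\chi_d(u)/u\ll D^{-\eta}\LL$. The number of ideals of norm at most $A$ is therefore
\[
\sum_{u\le U}\chi_d(u)\Bigl\lfloor\frac Au\Bigr\rfloor+\sum_{v\le A/U}\ \sum_{U<u\le A/v}\chi_d(u)=AL(1,\chi_d)+O(AD^{-\eta}\LL).
\]
By Siegel's bound $L(1,\chi_d)\gg D^{-\eta/2}$, this is $\gg AD^{-\eta/2}$. At most $\tau(n)$ ideals have norm $n$, so $\gg AD^{-\eps}$ integers $n\le A$ are norms.

Write such an integer as $n=eak^2$, with $ea$ squarefree, $e\mid N$ and $(a,N)=1$. No prime factor of $a$ is inert, so $a\in\mathcal N$. It follows that
\[
AD^{-\eps}\ll\tau(N)\sum_{a\in\mathcal N}\sqrt{A/a}\ll\sqrt{A\,\#\mathcal N},
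\]
and hence $\#\mathcal N\gg D^{1/4-\eps}$.

\step{Choice of the points} List $\mathcal N$ in decreasing order and keep every $J$-th element, starting with the first, where $J:=\lceil ND^{2\eps}\LL\rceil$. This gives $m\ge\#\mathcal N/J$ integers $b_1>\dots>b_m$. The numbers $y_i:=y(b_i)$ satisfy
\[
y_1\ge y(A)\ge6\LL,\qquad y_{i+1}-y_i\ge\frac{\pi J\sqrt D}{NA^2}\ge3\LL .
\]
Let $\mf b_i$ be a primitive ideal of norm $b_i$. Then $\mf b_i\mf n$ is primitive. By Lemma \ref{log}, Proposition \ref{sep} applies with $Q=P_1$, $t_i=[\mf b_i]$ and $\Delta=3\LL$. It gives $r_d\ge m/2\gg D^{1/4-4\eps}$. Since $\eps$ is arbitrary, the theorem follows.
\fin

By \eqref{eigen}, this is also a non-vanishing theorem.

\begin{corollary}
For every $\eps>0$ and all but finitely many $d\in\mathcal D$, the function $L(E,\chi,s)$ has a simple zero at $s=1$ for at least $|d|^{1/4-\eps}$ characters $\chi$ of $G_d$.
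\end{corollary}

\begin{remark}
In a shorter range the independent points can be named. Let $D$ be large and $A:=(\sqrt D/(N\LL))^{1/3}$. If $\mf a_1,\dots,\mf a_m$ are primitive ideals whose norms are distinct, prime to $N$ and at most $A$, then the $P_{\mf a_i}$ are linearly independent. Indeed, Proposition \ref{sep} applies with $\Delta=\pi\sqrt D/(NA^2)=\pi A\LL$, and gives $m-r\le3/\pi<1$.
\end{remark}

\begin{remark}
Theorem \ref{rank} is ineffective because of Siegel's bound. Theorem \ref{qrh} removes this defect. By \eqref{pnt} there are $\gg A/\LL$ split primes up to $A:=(\sqrt D/(N\LL))^{1/2}$. Proposition \ref{sep} with $\Delta=3\LL$ then gives the effective bound $r_d\gg D^{1/4}\LL^{-3/2}$ for large $D$.
\end{remark}

\section{Asymptotic estimate of the angles between Heegner points}

For $t\in G_d$, let $q_t$ be the least norm of an integral ideal in $t$. Thus $q_t\le\sqrt D$. For $\Re s>-1/2$, define a multiplicative function $g_s$ by
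\[
g_s(p^j):=\frac{\lambda(p^j)-\lambda(p^{j-2})p^{-1-2s}}{1+p^{-1-2s}}\quad(p\nmid N),\qquad g_s(p^j):=\lambda(p)^j\quad(p\mid N),
\]
where $j\ge1$ and $\lambda(p^{-1}):=0$. We have $g_s(a)\ll a^\eps$ uniformly for $\Re s\ge-1/8$.

\begin{theorem}\label{angles}
If $d\in\mathcal D$ and $|d|$ is large, then, uniformly for $t\in G_d$,
\[
\frac{\langle P_1,P_t\rangle}{\langle P_1,P_1\rangle}=\frac{g_0(q_t)}{\sqrt{q_t}}+O\bigl((\log|d|)^{-1/2+\eps}\bigr).
\]
\end{theorem}

\begin{remark}
If $q_t$ is a prime $p\nmid N$, the main term is $a_p/(p+1)$. The two points are asymptotically orthogonal whenever $q_t\to\infty$.
\end{remark}

\begin{remark}
The proof begins like those of \cite{RV,Te2}; the second paper evaluates $\langle P_1,P_1\rangle$ with a power saving. We accept a logarithmic saving in order to treat every class. The off-diagonal terms are bounded in absolute value, as in work on the mixing conjecture (\cite{Kh,BBK}), by a method which goes back to Erd\H{o}s (\cite{Er}).
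\end{remark}

Let $w$ be the multiplicative function with $w(p):=1+\lambda(p)^2/4+4/p$ and $w(p^j):=3j+1$ for $j\ge2$. Since $|\lambda(p)|\le1+\lambda(p)^2/4\le2$, we have
\begin{equation}\label{w}
|g_s(a)|\le w(a)\le\tau(a)^2\qquad(\Re s\ge0).
\end{equation}
Also $w(p^j)$ increases with $j$, so $w=1*v$ with $v$ multiplicative and non-negative. Fix an ideal of norm $q_t$ in $t$; it is primitive. Let $\mathcal A_t(Y)$ be the set of the \emph{other} primitive ideals in $t$ of norm at most $Y$.

\begin{lemma}\label{sieve}
Let $D$ be large. For all $Y\ge1$ we have $\#\mathcal A_t(Y)\ll Y/\sqrt D$. For $D^{9/10}\le Y\le D^2$ we have
\[
\sum_{\mf a\in\mathcal A_t(Y)}w(\Nm\mf a)\ll\frac{Y}{\sqrt D}\LL^{1/2+\eps}.
\]
\end{lemma}

\step{Proof of Lemma \ref{sieve}} There is a form $F=qx^2+bxy+cy^2$ of discriminant $d$, with $q=q_t$, such that the primitive ideals in $t$ correspond to the pairs $\pm(x,y)$ of coprime integers. The norm is $F(x,y)$, and the fixed ideal corresponds to $\pm(1,0)$. We have $4qF=(2qx+by)^2+Dy^2$. An element of $\mathcal A_t(Y)$ thus has $0<|y|\le\ell_2:=2\sqrt{qY/D}$, and for each $y$ the integer $x$ lies in an interval of length $\ell_1:=2\sqrt{Y/q}$.

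Let $e$ be an integer with $1\le e\le\ell_1$. The form $F$ has at most $2^{\omega(e)}$ zeros in $\mathbb P^1(\Z/e\Z)$. This follows from Hensel's lemma at the primes $p\nmid d$, while for $p\mid d$ there is one zero modulo $p$ and none modulo $p^2$. Suppose that $(x,y)$ reduces to the zero $(\alpha:\beta)$, and put $k:=(\beta,e)$. Then $\beta x\equiv\alpha y\bmod e$, so $k\mid y$ and $y$ determines $x$ modulo $e/k$. This leaves at most $(2\ell_2/k)(2\ell_1k/e)$ pairs. Hence
\begin{equation}\label{level}
\#\{\mf a\in\mathcal A_t(Y):\ e\mid\Nm\mf a\}\ll\frac{2^{\omega(e)}}{e}\frac Y{\sqrt D}\qquad(e\le\ell_1).
\end{equation}
If $\mathcal A_t(Y)$ is not empty then $\ell_1\ge2$, and $e=1$ gives the first assertion.

For the second assertion, \eqref{level} is available for $e\le D^{1/5}$. Put $u:=\frac\eps3\log\LL$ and $z:=D^{1/u}$, so that $z\le D^{1/10}$. Write $\Nm\mf a=a'a''$, where $a'$ collects the prime factors up to $z$. Then $a''$ has at most $2u$ prime factors counted with multiplicity, so $w(a'')\le4^{2u}\le\LL^\eps$. By \eqref{level}, the ideals with $a'\le D^{1/10}$ contribute
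\[
\ll\LL^\eps\frac Y{\sqrt D}\sum_{e\le D^{1/10}}\frac{v(e)2^{\omega(e)}}e\ll\LL^\eps\frac Y{\sqrt D}\exp\Bigl(\sum_{p\le D}\frac{\lambda(p)^2}{2p}\Bigr)\ll\frac Y{\sqrt D}\LL^{1/2+\eps}.
\]
The last step is the Rankin--Selberg estimate $\sum_{p\le D}\lambda(p)^2/p\le\log\LL+O(1)$.

If $a'>D^{1/10}$, then $a'$ has a divisor $e$ with $D^{1/10}<e\le D^{1/5}$. Fix $B>0$ and put $\delta:=B/\log z$. By \eqref{level}, the number of such ideals is
\[
\ll\frac Y{\sqrt D}D^{-\delta/10}\prod_{p\le z}\Bigl(1+2\sum_{j\ge1}p^{j(\delta-1)}\Bigr)\ll_B\frac Y{\sqrt D}\LL^{2-B\eps/30},
\]
because $\sum_{p\le z}(p^\delta-1)/p\ll_B1$. The inequality of van der Corput and Landreau (\cite{La}) states that $\tau(a)^4\ll\sum_{e\mid a,\ e\le a^{1/10}}\tau(e)^{C}$ for an absolute constant $C$. With \eqref{w} and \eqref{level}, it gives
\[
\sum_{\mf a\in\mathcal A_t(Y)}w(\Nm\mf a)^2\ll\frac Y{\sqrt D}\LL^{C'}
\]
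for an absolute constant $C'$. If $B$ is large enough in terms of $\eps$, the Cauchy--Schwarz inequality shows that the ideals with $a'>D^{1/10}$ contribute $O(Y/\sqrt D)$.
\fin

\step{Proof of Theorem \ref{angles}} Put
\[
Z(s):=\sum_{k\ge1}\frac{\lambda(k^2)}{k^{1+2s}}=\frac{L^{(N)}(\mathrm{Sym}^2f,1+2s)}{\zeta^{(N)}(2+4s)}\prod_{p\mid N}\Bigl(1-\frac{\lambda(p)^2}{p^{1+2s}}\Bigr)^{-1},
\]
where the symmetric square has its centre at $1/2$. This function is holomorphic and of polynomial growth on $\Re s\ge-1/8$, and $Z(0)\ne0$ (\cite[\S5.12]{IK}). If $p\nmid N$ has Satake parameters $\alpha^{\pm1}$, then
\[
\sum_{i\ge0}\lambda(p^{j+2i})x^i=\frac{\lambda(p^j)-\lambda(p^{j-2})x}{(1-\alpha^2x)(1-\alpha^{-2}x)}\qquad(j\ge1),
\]
and for $j=0$ the numerator is $1+x$. Hence $\sum_k\lambda(ak^2)k^{-1-2s}=g_s(a)Z(s)$.

The functional equation in Theorem \ref{gz} gives
\[
L_t'(1)=\frac2{2i\pi}\int_{(2)}X^s\Gamma(1+s)^2L_t(1+s)\frac{\mathrm ds}{s^2}.
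\]
Each integral ideal in $t$ is uniquely a positive integer times a primitive ideal in $t$. Therefore
\begin{equation}\label{afe}
L_t'(1)=2\sum_{\substack{\mf a\in t\\ \text{primitive}}}\frac{I(\Nm\mf a)}{\sqrt{\Nm\mf a}},\qquad I(a):=\frac1{2i\pi}\int_{(2)}g_s(a)W(s)\Bigl(\frac Xa\Bigr)^s\frac{\mathrm ds}{s^2},
\end{equation}
where $W(s):=\Gamma(1+s)^2L^{(N)}(1+2s,\chi_d)Z(s)$.

\step{Estimate of the error term} Integrating on $\Re s=1/4$ or on $\Re s=2$ gives
\[
I(a)\ll w(a)\min\bigl((D/a)^{1/4},(D/a)^2\bigr).
\]
By Lemma \ref{sieve}, the ideals of $\mathcal A_t(Y)$ of norm greater than $Y/2$ contribute to \eqref{afe} at most a constant times
\[
\min\bigl((Y/D)^{1/4},(D/Y)^{3/2}\bigr)\times\begin{cases}\LL^{1/2+\eps}&\text{if }D^{9/10}\le Y\le D^2,\\ Y^{1/100}&\text{otherwise.}\end{cases}
\]
The sum of these bounds over the powers of two $Y$ is $O(\LL^{1/2+\eps})$.

\step{Contribution of the ideal of least norm} Write $q=q_t$, and move the contour in $I(q)$ to $\Re s=-1/64$. Since $q\le\sqrt D$, the new integral is $O(D^{-1/200})$ by \eqref{little}. The residue at $s=0$ is
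\[
W(0)\Bigl(g_0(q)\Bigl(\log\frac Xq+\frac{W'}W(0)\Bigr)+\partial_sg_s(q)\big|_{s=0}\Bigr)=W(0)\bigl(g_0(q)\LL+O(q^\eps\log\LL)\bigr),
\]
by \eqref{little} and Cauchy's inequality for the derivative.

\step{Conclusion} We have $|W(0)|\gg1/\log\LL$ by \eqref{little}. Altogether
\[
L_t'(1)=2W(0)\LL\Bigl(\frac{g_0(q_t)}{\sqrt{q_t}}+O(\LL^{-1/2+2\eps})\Bigr).
\]
Divide by the same formula for $t=1$ and apply Theorem \ref{gz}.
\fin

\section{Heegner points in a group of finite rank}

\begin{theorem}\label{count}
If $\Sigma$ is a subgroup of $E(\overline\Q)$ with $\dim_\Q\Sigma\otimes\Q=r$, then the number of triples $(d,\mf n,t)$ with $d\in\mathcal D$ whose Heegner point lies in $\Sigma$ is $O(1+r^{46})$. The implied constant depends only on $E$ and $\Phi$.
\end{theorem}

\begin{remark}
A.~Buium and B.~Poonen (\cite{BP}) proved by equidistribution that this number is finite. J.~Pila and J.~Tsimerman (\cite[Corollaries 1.3 and 1.4]{PT}) bounded it by an ineffective function of $r$, using o-minimality. Both results apply to all CM points and to Shimura curves, which are not treated here.
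\end{remark}

\subsection{Setting up}

Two Hilbert class fields may share a subfield which is abelian over $\Q$. We therefore discard the genus characters. Let $G_d^2$ be the subgroup of squares and put
\[
\Pi_d:=1-\frac1{\#G_d^2}\sum_{\gamma\in G_d^2}\gamma .
\]
This acts as an orthogonal projection on $E(\HH)\otimes\R$. For fixed $d$ and $\mf n$, and for $T\subset G_d$, let $\rho(T)$ be the dimension of the span of the $\Pi_dP_t$, $t\in T$. We bound $\rho(T)$ from below by means of the angles when $T$ is small, and by means of the cusp when $T$ is large.

\subsection{Small sets of conjugates}

\begin{proposition}\label{small}
If $D$ is large and $\#T=n\ge1$, then $\rho(T)\gg\min(n,\LL)^{1-\eps}$.
\end{proposition}

\step{Proof of Proposition \ref{small}} Let $c(t)$ be the ratio in Theorem \ref{angles}. At most $\tau(q)$ classes have $q_t=q$. If $S$ is any set of $k$ classes, we separate those with $q_t\le k$ from the others and obtain
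\begin{equation}\label{l2}
\sum_{t\in S}c(t)^2\ll k^\eps+k\LL^{-1+\eps}.
\end{equation}
Genus theory and \eqref{little} give $\#G_d^2\gg D^{1/4}$. By \eqref{l2} and the Cauchy--Schwarz inequality, the mean of $c$ on any coset of $G_d^2$ is $O(\LL^{(-1+\eps)/2})$. Now
\[
c^*(t):=\frac{\langle\Pi_dP_1,\Pi_dP_t\rangle}{\langle P_1,P_1\rangle}
\]
equals $c(t)$ minus the mean of $c$ on $tG_d^2$. So $c^*$ also satisfies \eqref{l2}, and $c^*(1)\ge1/2$.

The real symmetric matrix $C:=(c^*(t^{-1}t'))_{t,t'\in T}$ has rank $\rho(T)$. The Cauchy--Schwarz inequality for its eigenvalues gives
\[
\rho(T)\ge\frac{(\operatorname{tr}C)^2}{\operatorname{tr}C^2}\gg\frac{n^2}{n^{1+\eps}+n^2\LL^{-1+\eps}} .
\]
\fin

\subsection{Large sets of conjugates}

\begin{proposition}\label{large}
If $D$ is large and $1\le\#T=n\le D^{1/5}$, then $\rho(T)\gg n^{1/5}\LL^{-8}$.
\end{proposition}

\begin{remark}
We look for a translate of $T$ which enters the cusp at many different heights. The difficulty is that its points in the cusp might all have nearly the same height. To exclude this we use ideals with one small and one large prime factor, and take cancellation from the small factor only. This use of a short factor is borrowed from K.~Matom\"aki and M.~Radziwi\l\l\ (\cite{MR}).
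\end{remark}

\step{Proof of Proposition \ref{large}} Put
\[
M:=n^{1/5},\qquad U:=n^{4/5},\qquad A:=\frac{\sqrt D}{n\LL^2}.
\]
Since $\rho(T)\ge1$ by Proposition \ref{small}, we may assume that $M\ge\LL^8$. Then $U\ge\LL^{32}>N$ and $A\ge D^{1/4}>2U$. Let $\mathcal P$ and $\mathcal Q$ be the sets of split prime ideals with norm in $(U,2U]$ and in $(A,2A]$ respectively. Put
\[
P(\chi,u):=\sum_{\mf p\in\mathcal P}\chi(\mf p)(\Nm\mf p)^{iu}\log\Nm\mf p,\qquad
R(\chi,u):=\sum_{\mf q\in\mathcal Q}\sum_{t\in T}\chi(\mf q)\overline{\chi(t)}(\Nm\mf q)^{iu}.
\]
By \eqref{pnt}, we have $P(1,0)\asymp U$ and $S:=\#\mathcal Q\asymp A/\LL$. For $|u|\le M$ it also gives
\begin{equation}\label{P}
|P(\chi,u)|^2\ll\mathbf 1_{\chi=1}\frac{U^2}{1+u^2}+\frac{U^2\LL^4}M .
\end{equation}
For $\sigma\in G_d$ and $j\in\Z$, let $\nu(\sigma,j)$ be the sum of $\log\Nm\mf p$ over the pairs $(\mf p,\mf q)\in\mathcal P\times\mathcal Q$ such that
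\[
[\mf p\mf q]\in\sigma T\qquad\text{and}\qquad\lfloor M\log\Nm(\mf p\mf q)\rfloor=j .
\]
Each pair is counted for exactly $n$ values of $\sigma$, so
\begin{equation}\label{first}
\sum_{\sigma,j}\nu(\sigma,j)\asymp nUS .
\end{equation}

\step{Estimate of the second moment} The Fej\'er kernel gives, for real $x$,
\[
\mathbf 1_{|x|\le1/M}\le\frac2M\int_{-M}^M\Bigl(1-\frac{|u|}M\Bigr)e^{iux}\,\mathrm du .
\]
Expand the square, use this inequality, and apply Parseval's identity on $G_d$. This yields
\begin{equation}\label{second}
\sum_{\sigma,j}\nu(\sigma,j)^2\le\frac2M\int_{-M}^M\frac1{h_d}\sum_\chi|P(\chi,u)|^2|R(\chi,u)|^2\,\mathrm du .
\end{equation}
By orthogonality, $h_d^{-1}\sum_\chi|R(\chi,u)|^2$ is at most the number of $(\mf q,\mf q',t,t')\in\mathcal Q^2\times T^2$ with $[\mf q\overline{\mf q'}]=t/t'$. There are $nS$ solutions with $\mf q=\mf q'$. For the others, $\mf q\overline{\mf q'}$ is a primitive ideal of norm at most $4A^2$ in the class $t/t'$, and it determines $(\mf q,\mf q')$ up to two choices. By Lemma \ref{sieve}, and since $A^2\ge\sqrt D$,
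\[
\frac1{h_d}\sum_\chi|R(\chi,u)|^2\ll nS+\frac{n^2A^2}{\sqrt D}.
\]
Insert this bound, \eqref{P} and $|R(1,u)|\le nS$ into \eqref{second}. We obtain
\begin{equation}\label{second2}
\sum_{\sigma,j}\nu(\sigma,j)^2\ll\frac{(nUS)^2}{h_dM}\Bigl(1+\LL^4\frac{h_d}{nS}+\LL^4\frac{h_dA^2}{S^2\sqrt D}\Bigr)\ll\frac{(nUS)^2\LL^8}{h_dM},
\end{equation}
because $h_d\ll\sqrt D\LL$, $nS\gg\sqrt D\LL^{-3}$ and $A/S\ll\LL$.

\step{Choice of the translate} By \eqref{first}, \eqref{second2} and the Cauchy--Schwarz inequality, $\nu(\sigma,j)\neq0$ for $\gg h_dM\LL^{-8}$ pairs $(\sigma,j)$. Fix $\sigma$ for which this holds for $\gg M\LL^{-8}$ values of $j$, and keep every second such value. We obtain $m\gg M\LL^{-8}$ primitive ideals $\mf b_i$, prime to $N$, with $[\mf b_i]=\sigma t_i$ and $t_i\in T$. Their norms $b_1>\dots>b_m$ satisfy
\[
b_i\le4UA=\frac{4\sqrt D}{M\LL^2},\qquad \frac{b_i}{b_{i+1}}\ge e^{1/M}.
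\]
In particular $m\le D$. Put $y_i:=y(N^2b_i)$. Then $y_i\gg M\LL^2$ and $y_{i+1}-y_i\ge y_i/M\gg\LL^2$.

Let $Q:=P_{\mf n^2}-P_1$, so that $\sigma t_iQ=P_{\mf b_i\mf n^2}-P_{\mf b_i}$. The ideal $\mf b_i\mf n^3$ is primitive, so Lemma \ref{log} applies to both points. Since $y(b_i)=N^2y_i$, we get $\sigma t_iQ=z_i\bmod\Lambda$ with $\frac14e^{-y_i}\le|z_i|\le2e^{-y_i}$. By Proposition \ref{sep} with $\Delta=3\LL$, the points $\sigma t_iQ$ span a space of dimension at least $m/2$. Finally $[\mf n]^2\in G_d^2$, so in $E(\HH)\otimes\R$ we have
\[
\sigma t_iQ=\sigma([\mf n]^2-1)\Pi_dP_{t_i}.
\]
Hence $\rho(T)\ge m/2\gg M\LL^{-8}$.
\fin

\subsection{Varying the discriminant}

\step{Proof of Theorem \ref{count}} We first show that, for large $D$ and every $T\subset G_d$,
\begin{equation}\label{one}
\#T\ll\rho(T)^{46}.
\end{equation}
Let $n:=\#T$. If $n\le\LL$, this follows from Proposition \ref{small}. If $\LL<n\le D^{1/5}$, that proposition gives $\LL\ll\rho(T)^{41/40}$, and Proposition \ref{large} then gives $n\ll\rho(T)^5\LL^{40}\ll\rho(T)^{46}$. If $n>D^{1/5}$, Proposition \ref{large} applied to a subset of size $\lfloor D^{1/5}\rfloor$ gives $\rho(T)\gg D^{1/26}\ge n^{1/26}$.

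For each $d$, choose $\mf n$ so that $T_d:=\{t\in G_d:P_t\in\Sigma\}$ is as large as possible. The number to be estimated is at most $2^{\omega(N)}\sum_d\#T_d$.

The space $V:=E(\overline\Q)\otimes\C$ is the direct sum of its isotypic components under $\mathrm{Gal}(\overline\Q/\Q)$. Let $\Pi$ be the projection which kills the components of the one-dimensional representations and fixes the others. The group $\mathrm{Gal}(\HH/\Q)$ is generalized dihedral. Its irreducible representations are the one-dimensional ones, which are trivial on $G_d^2$, and those induced from the characters $\chi$ of $G_d$ with $\chi^2\ne1$. Thus $\Pi$ acts as $\Pi_d$ on $E(\HH)\otimes\C$. Moreover each of these induced representations has determinant $\chi_d$, and so determines $d$. The spaces $\Pi(E(\HH)\otimes\C)$, $d\in\mathcal D$, are therefore in direct sum. It follows that
\[
\sum_d\rho(T_d)\le\dim\Pi(\Sigma\otimes\C)\le r .
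\]
The discriminants which are too small for \eqref{one} contribute $O(1)$ points. Hence
\[
\sum_d\#T_d\ll1+\sum_d\rho(T_d)^{46}\le1+r^{46}.
\]
\fin

\section{Analysis of the results}

\subsection{The exponent $1/4$}

The table lists exponents $\delta$ such that $r_d\gg|d|^{\delta-\eps}$ for all large $|d|$, $d\in\mathcal D$.

\begin{center}
\begin{tabular}{|l|l|c|}
\hline
Method & Analytic input & $\delta$\\
\hline
Heights, \cite{Te1} & Michel's subconvex bound & $1/1057$\\
Cusp, \cite{MV} & Lindel\"of hypothesis & $1/10$\\
Heights, \cite{Te1} & a hypothetical Weyl bound for $L'(E,\chi,1)$ & $1/6$\\
Theorem \ref{rank} & theorems of Burgess and Siegel & $1/4$\\
Heights, \cite{Te1} & Lindel\"of hypothesis & $1/2$\\
\hline
\end{tabular}
\end{center}

\medskip
The conjectural exponent $1/2$ is not reached, and a better supply of ideals would not help our argument. Only $D^{1/4}$ norms are available below $D^{1/4}$, and the larger norms $a$ have $y(a)\ll D^{1/4}$. So at most $O(D^{1/4})$ of the numbers $y(a)$ can be mutually separated. The argument also needs a cusp. Unlike that of \cite{Te1}, it says nothing about points coming from compact Shimura curves.

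\subsection{The exponent $46$}

This exponent has not been optimized. The loss comes mostly from sets of conjugates whose size is a power of $\log|d|$, where Propositions \ref{small} and \ref{large} meet. The value $7/8$ in Theorem \ref{qrh} matters only for the numerical result. With other choices of $M$, $U$ and of the contour, any fixed zero-free half-plane $\Re s>1-\theta$ gives Theorem \ref{angles} unchanged, and Theorem \ref{count} with an exponent depending only on $\theta$.

\begin{thebibliography}{BBK}

\bibitem[BBK]{BBK} V.~Blomer, F.~Brumley, I.~Khayutin, \emph{The mixing conjecture under GRH}, arXiv:2212.06280.

\bibitem[BG]{BG} E.~Bombieri, W.~Gubler, \emph{Heights in Diophantine geometry}, Cambridge University Press, 2006.

\bibitem[BP]{BP} A.~Buium, B.~Poonen, \emph{Independence of points on elliptic curves arising from special points on modular and Shimura curves, I: global results}, Duke Math. J. 147 (2009).

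\bibitem[Bu]{Bu} D.A.~Burgess, \emph{On character sums and $L$-series, II}, Proc. London Math. Soc. (3) 13 (1963).

\bibitem[CT]{CT} D.~Cureton, J.~Thorner, \emph{A quasi-Riemann hypothesis for Dedekind zeta functions}, preprint, hexagon:2610.00200v2 (2026).

\bibitem[Er]{Er} P.~Erd\H{o}s, \emph{On the sum $\sum_{k=1}^x d(f(k))$}, J. London Math. Soc. 27 (1952).

\bibitem[GZ]{GZ} B.H.~Gross, D.~Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. 84 (1986).

\bibitem[HY]{HY} P.~Humphries, L.~Yang, \emph{Rankin--Selberg subconvexity via spectral reciprocity}, arXiv:2606.11451.

\bibitem[IK]{IK} H.~Iwaniec, E.~Kowalski, \emph{Analytic number theory}, AMS Colloquium Publications 53, 2004.

\bibitem[Kh]{Kh} I.~Khayutin, \emph{Joint equidistribution of CM points}, Ann. of Math. 189 (2019).

\bibitem[La]{La} B.~Landreau, \emph{A new proof of a theorem of van der Corput}, Bull. London Math. Soc. 21 (1989).

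\bibitem[Li]{Liu} B.~Liu, \emph{Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis}, arXiv:2610.26835.

\bibitem[MR]{MR} K.~Matom\"aki, M.~Radziwi\l\l, \emph{Multiplicative functions in short intervals}, Ann. of Math. 183 (2016).

\bibitem[MV]{MV} Ph.~Michel, A.~Venkatesh, \emph{Heegner points and non-vanishing of Rankin/Selberg $L$-functions}, Clay Math. Proc. 7 (2007), 169--183.

\bibitem[OA]{OA} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint, 30 September 2026.

\bibitem[PT]{PT} J.~Pila, J.~Tsimerman, \emph{Independence of CM points in elliptic curves}, arXiv:1907.02737.

\bibitem[RT]{RT} G.~Ricotta, N.~Templier, \emph{Comportement asymptotique des hauteurs des points de Heegner}, J. Th\'eor. Nombres Bordeaux 21 (2009).

\bibitem[RV]{RV} G.~Ricotta, T.~Vidick, \emph{Hauteur asymptotique des points de Heegner}, Canad. J. Math. 60 (2008).

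\bibitem[Te1]{Te1} N.~Templier, \emph{Sur le rang des courbes elliptiques sur les corps de classes de Hilbert}, Compos. Math. 147 (2011); arXiv:0811.2260.

\bibitem[Te2]{Te2} N.~Templier, \emph{A nonsplit sum of coefficients of modular forms}, Duke Math. J. 157 (2011).

\end{thebibliography}

\end{document}
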